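\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{lemma}{\bf Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title{Full aging and the $t^{-2/3}$ law for the gradient flow of pure $p$-spin spherical models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the gradient flow of the pure $p$-spin spherical model, $p\geq 3$, started independently of the disorder. In the thermodynamic limit, we prove that the distance from the energy to its threshold value is of exact order $t^{-2/3}$. We show that the overlap between the configurations at times $s\leq t$ lies between two powers of $s/t$, so that the time needed to forget a configuration is proportional to the age. We also establish the fluctuation-dissipation relation of Cugliandolo and Kurchan, with the predicted effective temperature. The proofs rest on a representation of the limiting dynamics as a deterministic gradient flow indexed by trees.
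\end{abstract}

{Keywords: spherical spin glass, aging, Cugliandolo-Kurchan equations, effective temperature}

\section{Introduction and main results.}

The equilibrium free energy of spherical spin glasses is known. The formula of A. Crisanti and H. J. Sommers \cite{CS} was proven by M. Talagrand \cite{Tal} for even interactions and by W.-K. Chen \cite{Chen} in general. The place of these models in the theory of glasses, however, comes largely from their failure to reach equilibrium. L. Cugliandolo and J. Kurchan \cite{CK} predicted three features of a quench to low temperature in the pure model with $p\geq 3$. The energy stops at a threshold value. The system ages: it forgets every past configuration, but more slowly as it grows older. Its response and its correlation are related as in equilibrium, but at an effective temperature different from that of the bath.

Their ansatz is invariant under reparametrizations of time. It therefore gives neither the speed at which the threshold is approached nor the growth of the relaxation time with the age. Finding these is known as the matching problem. At zero temperature, numerical integration suggests that the energy converges like $t^{-2/3}$ \cite{FFR,FZ}. For predictions at positive temperature and for mixtures, see \cite{KL,AL,LCLR}.

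On the rigorous side, G. Ben Arous, A. Dembo and A. Guionnet proved aging for $p=2$, where the dynamics can be diagonalized \cite{BDG1}, and derived the limiting equations for general $p$ \cite{BDG2}. These equations have been analyzed at high temperature \cite{DGM} and for Gibbs initial conditions \cite{DS}. Bounds on the energy were obtained in \cite{BGJ}, and M. Sellke \cite{Sel} proved that the Langevin dynamics attains the threshold energy in the limit of long times and low temperatures. This last work is the closest to ours. It identifies the limiting energy, but not the exponent of the convergence, the time scale of aging, or the effective temperature. In the present paper we determine all three at zero temperature.

Let us define the model. Fix $p\geq 3$. On $S_N=\{\sigma\in\mathbb{R}^N:\|\sigma\|^2=N\}$, let
$$
H_N(\sigma)=\frac{1}{\sqrt{p(p-1)}\,N^{(p-1)/2}}\sum_{1\leq i_1,\ldots,i_p\leq N}g_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},
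$$
with i.i.d. standard Gaussian coefficients. In this normalization the threshold energy is $2/p$. As in \cite{Chen}, large values of $H_N$ are favored, so the gradient flow on $S_N$ is
$$
\dot\sigma(t)=\nabla H_N(\sigma(t))-\frac{p}{N}H_N(\sigma(t))\,\sigma(t).
$$
We take $\sigma(0)\in S_N$ independent of the disorder. The limits in probability
$$
E(t)=\lim_{N\to\infty}\frac{H_N(\sigma(t))}{N},\qquad C(t,s)=\lim_{N\to\infty}\frac{\sigma(t)\cdot\sigma(s)}{N}
$$
exist. Together with the response function $R$, they solve the zero temperature form of the equations of \cite{CHS,CK}. Namely, with $\Sigma(t,u)=C(t,u)^{p-2}R(t,u)$ and $R(s,s)=1$, we have for $t\geq s$
\begin{align}
\partial_tR(t,s)&=-\mu(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)du,\label{CKR}\\
\partial_tC(t,s)&=-\mu(t)C(t,s)+\int_0^t\Sigma(t,u)C(u,s)du+\frac{1}{p-1}\int_0^sC(t,u)^{p-1}R(s,u)du,\label{CKC}\\
\mu(t)&=pE(t)=\frac{p}{p-1}\int_0^tC(t,u)^{p-1}R(t,u)du.\label{CKmu}
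\end{align}
A short derivation is included in Section \ref{trees}. The following are our main results. Throughout, $c$ and $K$ denote positive constants that depend only on $p$ and may change from line to line.

\begin{theorem}[The $t^{-2/3}$ law]\label{thm1}
For every $t\geq 1$,
$$
c\,t^{-2/3}\leq \frac{2}{p}-E(t)\leq K\,t^{-2/3}.
$$
\end{theorem}

\begin{theorem}[Full aging]\label{thm2}
For every $t\geq s\geq 0$,
$$
c\left(\frac{1+s}{1+t}\right)^{K}\leq C(t,s)\leq K\left(\frac{1+s}{1+t}\right)^{2/(3p)}.
$$
\end{theorem}

\begin{theorem}[The effective temperature]\label{thm3}
The function $R$ is nonnegative, and for every $q\in[0,1)$,
\begin{align}\label{FD}
\lim_{t\to\infty}\int_0^tR(t,s)\,I(C(t,s)\geq q)\,ds=1+(p-2)(1-q).
\end{align}
Moreover,
\begin{align}\label{tri}
\lim_{t\to\infty}\int_0^t\!\!\int_0^t\left|C(s,u)-\frac{\min(C(t,s),C(t,u))}{\max(C(t,s),C(t,u))}\right|R(t,s)R(t,u)\,ds\,du=0.
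\end{align}
\end{theorem}

\noindent
Theorem \ref{thm2} says that $C(t,s)\to0$ if and only if $(1+t)/(1+s)\to\infty$, which is what we mean by full aging. It contains the hypothesis of weak ergodicity breaking, $C(t,s)\to 0$ for fixed $s$, on which \cite{CK} is built. Equation \eqref{FD} is the predicted straight line in the plot of integrated response against correlation. The inverse effective temperature is thus $p-2$, which is the absolute value of the slope of the complexity \cite{ABC} at the threshold. Equation \eqref{tri} is the predicted form $C(s,u)\approx h(u)/h(s)$, on the set of times that carry the response. We do not prove this form at all times, nor that $C(as,s)$ converges as $s\to\infty$. Mixtures and positive temperatures are not treated.

Here is the idea behind the exponent. We realize the limit as a unit vector whose coordinates are indexed by trees. Let $\lambda$ be the distance to the threshold. A sum of squares inequality shows that this vector must be spread over at least $c/\lambda$ different heights. On the other hand, its mass moves toward greater heights like a front with speed $\sqrt{\lambda}$. Balancing $t\sqrt\lambda$ against $1/\lambda$ gives $\lambda\asymp t^{-2/3}$. Section \ref{energy} makes this rigorous, and Section \ref{aging} derives the other two theorems from near equality in the same inequality.

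\section{The gradient flow on trees.}\label{trees}

\noindent In this section we construct the limiting dynamics. Set $d=p-1$. Let $\T$ be the set of finite ordered $d$-ary trees. An element of $\T$ is either the leaf $\circ$, of height $0$, or a tuple $\tau=(\tau_1,\ldots,\tau_d)$ of trees, called its children. In the second case its height is one more than the largest height of a child.

For $x\in\ell^2(\T)$ we write $x_{\leq h}$ and $x_{>h}$ for the restrictions of $x$ to trees of height at most $h$ and greater than $h$. We call $\sum_{\tau\in A}x_\tau^2$ the mass of $x$ on $A$. Let $e$ be the indicator of $\circ$. Define
$$
z(x)_\circ=0,\qquad z(x)_\tau=\frac{x_{\tau_1}\cdots x_{\tau_d}}{\sqrt d},\qquad \Phi(x)=\la x,z(x)\ra .
$$
Then $\nabla\Phi(x)=z(x)+Dz(x)^*x$, and
\begin{align}\label{zz}
\la z(x),z(y)\ra=\frac{\la x,y\ra^d}{d},\qquad Dz(x)^*z(y)=\la x,y\ra^{d-1}y,\qquad Dz(x)^*e=0.
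\end{align}
Since $\Phi$ is a bounded homogeneous polynomial of degree $p$, the equation
\begin{align}\label{flow}
\dot x=\nabla\Phi(x)-p\Phi(x)x,\qquad x(0)=e,
\end{align}
has a global solution on the unit sphere, and $\frac{d}{dt}\Phi(x)=\|\dot x\|^2$. The coefficients of $\Phi$ are nonnegative. Hence all coordinates of $x(t)$ are nonnegative, and $x_\circ(t)>0$.

\begin{proposition}\label{prop1}
The limits $E$ and $C$ exist, and $E(t)=\Phi(x(t))$, $C(t,s)=\la x(t),x(s)\ra$. Let $\mu=pE$ and let $R$ solve \eqref{CKR}. Then $R\geq0$ and
\begin{align}
x(t)&=R(t,0)e+\int_0^tR(t,u)z(x(u))du,\label{rep}\\
\dot x(t)&=-\mu(t)x(t)+z(x(t))+\int_0^t\Sigma(t,u)x(u)du.\label{mem}
\end{align}
In particular, \eqref{CKC} and \eqref{CKmu} hold.
\end{proposition}

\noindent Tree expansions of iterative algorithms are well known; see \cite{BLM,JP}. The first part of the proof is the Gaussian conditioning argument of \cite{Bol}.

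\begin{proof}
Put $f_N(y)=H_N(\sqrt Ny)/N=(pdN)^{-1/2}\la G,y^{\otimes p}\ra$, where $G$ is a standard Gaussian vector in $\Sym^p(\mathbb{R}^N)$. Define increasing sequences of finite dimensional spaces by $U_{-1}=V_{-1}=\{0\}$, $U_0=\mathbb{R}e$, $V_0=\mathbb{R}\sigma(0)$ and
$$
U_{k+1}=U_0+\mathrm{span}\,z(U_k),\qquad V_{k+1}=V_0+\mathrm{span}\,\nabla f_N(V_k).
$$
By \eqref{zz}, $\nabla\Phi(U_k)\subset U_{k+1}$. We claim that for each $k$ and all large $N$ there is a random isometry $L_N$ of $U_k$ onto $V_k$ that maps $e$ to $\sigma(0)/\sqrt N$ and $U_{k-1}$ onto $V_{k-1}$, and for which
\begin{align}\label{conv}
\nabla f_N\circ L_N-L_N\circ\nabla\Phi\to0\quad\mbox{on $U_{k-1}$},
\end{align}
locally uniformly and in probability.

This is trivial for $k=0$. Assume it for $k$, and condition on $\sigma(0)$ and on the restriction of $\nabla f_N$ to $V_{k-1}$. This determines $V_k$. The coordinates of $G$ with at least two factors orthogonal to $V_{k-1}$ remain independent standard Gaussians.

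In the restriction of $f_N$ to $V_k$, the monomials of degree at least two in $V_k\ominus V_{k-1}$ therefore have coefficients of order $N^{-1/2}$. The restriction of $\Phi$ to $U_k$ has no such monomials. Indeed, by \eqref{zz} it equals $\la x,z(\Pi x)\ra$, where $\Pi$ is the projection on $U_{k-1}$. The other monomials are determined by the gradients in \eqref{conv}. Thus $f_N\circ L_N\to\Phi$ on $U_k$, which takes care of the components of the gradients in $V_k$ and $U_k$.

Next, view $\nabla f_N(v)$ as a linear function of $v^{\otimes d}$. Its component orthogonal to $V_k$ vanishes on $\Sym^d(V_{k-1})$. It maps an orthonormal basis of $\Sym^d(V_k)\ominus\Sym^d(V_{k-1})$ to independent Gaussian vectors in $V_k^\perp$ with covariance $(dN)^{-1}\mathrm{Id}$. These vectors are asymptotically orthogonal, with norms tending to $d^{-1/2}$. The component of $\nabla\Phi(x)$ orthogonal to $U_k$ is $z(x)-z(\Pi x)$, and it maps the corresponding basis to an orthogonal basis of $U_{k+1}\ominus U_k$ with norms $d^{-1/2}$. We extend $L_N$ by matching the two families after orthonormalization, and the claim follows.

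The first $k$ steps of an Euler scheme for \eqref{flow} stay in $U_k$. By the claim, their images under $L_N$ approximate the Euler scheme for $\sigma(t)/\sqrt N$. The injective norm of $G$ is at most $K\sqrt N$ with probability tending to one. On this event both vector fields are $K$-Lipschitz on the ball of radius two, so the discretization error tends to zero with the step, uniformly in $N$. This proves the first assertion.

The solution of \eqref{CKR} is given by the series (see \cite{GM})
\begin{align}\label{NC}
R(b,a)=e^{-\int_a^b\mu}\sum_{n\geq0}\sum_{P}\int_{a<t_1<\cdots<t_{2n}<b}\ \prod_{\{i,j\}\in P}C(t_i,t_j)^{d-1}dt_1\cdots dt_{2n},
\end{align}
where $P$ runs over the noncrossing pairings of $\{1,\ldots,2n\}$. One checks this by differentiating in $b$ and splitting $P$ at the partner of the last point. Hence $R\geq0$.

Let $y(t)$ be the right-hand side of \eqref{rep}. By \eqref{CKR} and \eqref{zz},
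$$
\dot y=-\mu y+z(x)+\int_0^t\Sigma(t,u)y(u)du,\qquad Dz(x(t))^*y(t)=\int_0^t\Sigma(t,u)x(u)du.
$$
So $v=x-y$ solves $\dot v=-\mu v+Dz(x)^*v+\int_0^t\Sigma(t,u)v(u)du$ with $v(0)=0$, and $v=0$ by Gronwall's inequality. This gives \eqref{rep} and \eqref{mem}. Finally, pairing \eqref{mem} with $x(s)$ gives \eqref{CKC}, and pairing \eqref{rep} with $z(x(t))$ gives \eqref{CKmu}.
\end{proof}

\section{Proof of the $t^{-2/3}$ law.}\label{energy}

\noindent This section contains the proof of Theorem \ref{thm1}. Put
$$
\lambda(t)=2-\mu(t)=p\left(\frac2p-E(t)\right),\qquad \kappa=\frac{p-2}{2}>0.
$$
Note that $\dot\lambda=-p\|\dot x\|^2$. We prove a static inequality, a bound on the speed at which mass moves to larger trees, and a lower bound on the dissipation of energy.

\smallskip

\noindent{\bf A sum of squares.} Fix $t$ and write $x=x(t)$, $z=z(x)$ and $\lambda=\lambda(t)$. An {\it arrangement} consists of intervals $I_\tau\subset[0,1]$ with disjoint interiors and lengths $x_\tau^2$, together with numbers $r_\tau\in(0,1]$ for $\tau\neq\circ$, such that
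$$
\max_{i\leq d}\,\sup I_{\tau_i}\leq r_\tau\leq\inf I_\tau .
$$
For almost every $u\in[0,1]^d$, there is a unique tree $\tau(u)$ whose $i$-th child has $u_i$ in its interval for each $i$. Let $\bar u=\max_iu_i$.

\begin{lemma}\label{sos}
For every arrangement,
\begin{align}\label{sos1}
\frac{2\lambda}{p}\geq\sum_{\tau\neq\circ}(z_\tau-r_\tau^\kappa x_\tau)^2+\frac1d\int_{[0,1]^d}\left(\bar u^{-\kappa}-r_{\tau(u)}^{-\kappa}\right)du,
\end{align}
and the integrand is at least $\kappa(r_{\tau(u)}-\bar u)\geq0$.
\end{lemma}

\begin{proof}
With all sums over $\tau\ne\circ$,
$$
2\Phi(x)=\sum r_\tau^\kappa x_\tau^2+\sum r_\tau^{-\kappa}z_\tau^2-\sum r_\tau^{-\kappa}(z_\tau-r_\tau^\kappa x_\tau)^2.
$$
The first sum is at most $\int_0^1r^\kappa dr=2/p$. The second equals $d^{-1}\int r_{\tau(u)}^{-\kappa}du$, while $d^{-1}\int\bar u^{-\kappa}du=\int_0^1r^{d-1-\kappa}dr=2/p$. Since $2\lambda/p=4/p-2\Phi(x)$ and $\bar u\leq r_{\tau(u)}\leq1$, both assertions follow.
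\end{proof}

\noindent The inequality $\lambda\geq0$ is a form of the known bound on the energy reached by stable algorithms \cite{Sub,AMS,HS}. What we need are the two remainder terms.

Let $q_h=q_h(t)=\|x_{\leq h}\|^2$, $q_{-1}=0$ and $w_h=q_h-q_{h-1}$. Let $\tilde z(x)$ be the vector that equals $q_{h-1}^\kappa x_\tau$ on trees $\tau$ of height $h$. For $A\subset\T$, define a level function by
$$
n_A(\circ)=0,\qquad n_A(\tau)=\max_{i\leq d}n_A(\tau_i)+I(\tau_1,\ldots,\tau_d\in A).
$$
Thus $n_\T$ is the height.

\begin{lemma}\label{static}
For every integer $k\geq0$,
\begin{align}\label{st1}
\|z(x)-\tilde z(x)\|^2\leq\lambda,\qquad \max_hw_h^{\kappa+2}\leq K\lambda,\qquad q_k^{p/2}\leq K(k+1)\lambda.
\end{align}
Moreover, if $x$ has mass at least $\eps$ on $A\cap\{n_A\leq k\}$, then
\begin{align}\label{st2}
(k+1)\lambda\geq c\,\eps^p.
\end{align}
\end{lemma}

\begin{proof}
Place the intervals from left to right in order of increasing height, and take $r_\tau=q_{h-1}$ at height $h$. The first term of \eqref{sos1} gives the first inequality in \eqref{st1}. The second term gives
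$$
\lambda\geq\sum_{h\geq0}\int_{q_{h-1}}^{q_h}r^\kappa\left(1-\frac{r^\kappa}{q_h^\kappa}\right)dr\geq c\sum_{h\geq0}q_h^{\kappa-1}w_h^2,
$$
where we kept only the upper half of each interval. Since $w_h\leq q_h\leq1$, this bounds $w_h^{\kappa+2}$. It also gives, by the Cauchy-Schwarz inequality,
$$
q_k^{p/4}\leq K\sum_{h\leq k}q_h^{p/4-1}w_h\leq K\sqrt{(k+1)\lambda}.
$$

For \eqref{st2}, order the trees first by $n_A$ and then by height, breaking ties arbitrarily. Children precede their parent in this order. Placing the intervals accordingly and taking $r_\tau=\inf I_\tau$, we obtain an arrangement. Split the union of the intervals of $A\cap\{n_A\leq k\}$ into a lower part $B'$ and an upper part $B$ of equal measure. Let $B_n$ be the part of $B$ at level $n$.

If $u_1\in B_n$ and $u_2,\ldots,u_d\in B'$, then $\bar u=u_1$ and $\tau(u)$ has level $n+1$, so that $r_{\tau(u)}\geq\sup B_n$. Therefore
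$$
\lambda\geq c\,|B'|^{d-1}\sum_{n\leq k}\int_{B_n}(\sup B_n-u_1)du_1\geq c\,\eps^{d-1}\sum_{n\leq k}|B_n|^2\geq\frac{c\,\eps^{d+1}}{k+1}.\qedhere
$$
\end{proof}

\smallskip

\noindent{\bf The speed of propagation.} Let $m_A(t)$ be the mass of $x(t)$ on $A$.

\begin{lemma}\label{speed}
For every $A\subset\T$ and $0<\theta\leq1$,
$$
\sum_{\tau}e^{\theta n_A(\tau)}x_\tau(t)^2\leq\exp\left(2\int_0^t\big(\lambda(u)+\theta^2m_A(u)\big)du\right).
$$
\end{lemma}

\begin{proof}
Let $a_\tau=e^\theta$ if all children of $\tau$ lie in $A$, and $a_\tau=1$ otherwise. Define weights by $\varphi_\circ=1$ and $\varphi_\tau=a_\tau\sum_i\varphi_{\tau_i}$. By induction, $\varphi_\tau\geq e^{\theta n_A(\tau)}$. For $M=\sum\varphi_\tau x_\tau^2$, equation \eqref{flow} gives
$$
\frac12\dot M=-\mu M+\sum_{\tau\neq\circ}(1+a_\tau)x_\tau z_\tau\sum_{i\leq d}\varphi_{\tau_i}.
$$
We use
$$
(1+a_\tau)x_\tau z_\tau\leq a_\tau x_\tau^2+\frac{(1+a_\tau)^2}{4a_\tau}z_\tau^2\leq a_\tau x_\tau^2+z_\tau^2+\theta^2z_\tau^2\,I(\tau_1,\ldots,\tau_d\in A).
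$$
The three terms contribute at most $M$, $M$ and $\theta^2m_A^{d-1}M$, respectively. Since $d\geq 2$, we get $\dot M\leq2(\lambda+\theta^2m_A)M$, and $M(0)=1$.

To justify the differentiation, perform this computation for the flow of $\Phi$ restricted to the finitely many trees of height at most $n$. As $n\to\infty$, these flows converge to $x$ locally uniformly in time by Gronwall's inequality. Fatou's lemma then gives the assertion.
\end{proof}

\smallskip

\noindent{\bf The dissipation of energy.} If $x$ moves too slowly compared with $\lambda$, the series \eqref{NC} grows exponentially, and \eqref{CKmu} forbids this. The next lemma is the sharp form of this observation.

\begin{lemma}\label{loj}
There are constants $L_0$ and $K_0$ such that for all $L\geq L_0$ and $s\geq0$,
$$
\lambda(s)-\lambda(s+L^{5/2})\leq L^{-5/2}\quad\Longrightarrow\quad\lambda(s+L^{5/2})\leq K_0L^{-2}.
$$
\end{lemma}

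\begin{proof}
Let $W=L^{5/2}$. The hypothesis gives $\int_s^{s+W}\|\dot x\|^2\leq1/W$. For $s\leq a\leq b\leq s+W$, we have
$$
2(1-C(b,a))=\|x(b)-x(a)\|^2\leq(b-a)\int_a^b\|\dot x\|^2\leq1.
$$
Thus $C(b,a)\geq1/2$. Using also \eqref{CKmu} and $\mu\leq2$, we obtain
\begin{align}\label{loj1}
-\log C(b,a)\leq(b-a)\int_a^b\|\dot x\|^2,\qquad\int_s^bR(b,u)du\leq K.
\end{align}

We bound $R$ from below by a change of measure in \eqref{NC}. For $j\geq-1$, let
$$
\psi(j)=Z^{-1}(j+1)^{2/3}e^{-j/L},
$$
where $Z^2\asymp L^{7/3}$ is chosen so that $\sum\psi(j)^2=1$. Let $(J_u)_{u\in\mathbb{R}}$ be the stationary chain on $\{0,1,\ldots\}$ that jumps from $j$ to $j\pm1$ at rate $\psi(j\pm1)/\psi(j)$. It has bounded rates and is reversible with respect to $\psi^2$. Write its total jump rate at $j$ as $2+V(j)$.

An {\it arc} is a maximal time interval on which $J\geq j$, for some $j\geq1$. Paths from $0$ to $0$ correspond bijectively to noncrossing pairings of their jump times, the pairs being the endpoints of the arcs. The product of the jump rates along such a path is one. Consequently \eqref{NC} reads
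\begin{align}\label{loj2}
\psi(0)^2R(b,a)=e^{\int_a^b\lambda}\,\mathbb{E}\Big[I(J_a=J_b=0)\,e^{\int_a^bV(J_u)du}\prod_{\mathrm{arcs}\ [a',b')\subset[a,b]}C(b',a')^{d-1}\Big].
\end{align}

Since $V$ is the second difference of $\psi$ divided by $\psi$, we have $|V(j)|\leq K((j+1)^{-2}+L^{-2})$. Hence $\mathbb{E}|V(J_0)|\leq KL^{-2}$.

Let $\pi_i=\sum_{j\geq i}\psi(j)^2\leq Ke^{-3i/(2L)}$. The mean passage time from $i$ to $i-1$ is $\pi_i/(\psi(i-1)\psi(i))$. In stationarity, the mean waiting time until $J<j$ is therefore $\sum_{i\geq j}b_i$, where
$$
b_i=\frac{\pi_i^2}{\psi(i-1)\psi(i)}\leq KL^{7/3}i^{-4/3}e^{-i/L}.
$$
In particular, the mean waiting time for a visit to $0$ is at most $KL^{7/3}=o(W)$. By reversibility, the total length of the arcs that contain a given time has mean $2\sum_{i\geq1}ib_i\leq KL^3$. With \eqref{loj1}, these estimates yield
$$
\mathbb{E}\Big[\int_s^{s+W}|V(J_u)|du-(d-1)\sum_{\mathrm{arcs}\ [a',b')\subset[s,s+W]}\log C(b',a')\Big]\leq\frac{KW}{L^2}+\frac{KL^3}{W}\leq KL^{1/2}.
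$$

For large $L$, the following two events therefore hold together with probability at least $1/2$. The nonnegative quantity in brackets is at most $KL^{1/2}$, and $J$ spends time at least $c$ at $0$ in each of the first and last thirds of $[s,s+W]$. Integrate \eqref{loj2} over $a$ in the first third and $b$ in the last third. Since $\lambda$ is nonnegative and nonincreasing, \eqref{loj1} gives
$$
KW\geq c\exp\left(\frac W3\lambda(s+W)-KL^{1/2}\right).
$$
Taking logarithms finishes the proof.
\end{proof}

\smallskip

\noindent{\bf Proof of Theorem \ref{thm1}.} Apply Lemma \ref{loj} on consecutive intervals of length $L^{5/2}$. Since $\lambda\geq0$, we see that from any time $s$ the level $K_0L^{-2}$ is reached within a further time $\lambda(s)L^5+L^{5/2}$. In particular $K_0L_0^{-2}$ is reached in finite time, and passing from $4K_0L^{-2}$ to $K_0L^{-2}$ takes time at most $KL^3$. Summing over $L=2^nL_0$ gives $\lambda(t)\leq Kt^{-2/3}$. Consequently,
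\begin{align}\label{Lam}
\int_0^t\lambda(u)du\leq Kt^{1/3}.
\end{align}

Now use Lemma \ref{speed} with $A=\T$ and $\theta=(1+t)^{-1/3}$. Its right-hand side is at most $\exp(K(1+t)^{1/3})$. By Markov's inequality, there is a positive integer $k(t)\leq K(1+t)^{2/3}$ such that
\begin{align}\label{tail}
1-q_{nk(t)}(t)\leq e^{-n}\quad\mbox{for all $n\geq1$}.
\end{align}
Taking $n=1$ and $k=k(t)$ in \eqref{st1}, we obtain $\lambda(t)\geq c(1+t)^{-2/3}$.\hfill$\Box$

\section{Proof of aging and of the fluctuation-dissipation relation.}\label{aging}

\noindent We turn to Theorems \ref{thm2} and \ref{thm3}. The upper bound on $C$ is already available. Split the heights at the positive multiples of $k(s)$ and apply the Cauchy-Schwarz inequality on each block. By \eqref{tail}, \eqref{st1} and Theorem \ref{thm1},
\begin{align}\label{Cup}
C(t,s)\leq\sum_{n\geq0}e^{-n/2}\,q_{(n+1)k(s)}(t)^{1/2}\leq K\big(k(s)\lambda(t)\big)^{1/p}\leq K\left(\frac{1+s}{1+t}\right)^{2/(3p)}.
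\end{align}
The remaining statements require a description of the geometry of the trajectory. Below, $o(1)$ denotes a quantity that tends to zero uniformly as the smallest of the times involved tends to infinity.

\smallskip

\noindent{\bf Branching.} Two late states are proportional up to some height and orthogonal above it.

\begin{lemma}\label{branch}
For all $s,t$, there is an integer $j=j(s,t)\geq-1$ such that
\begin{align}\label{br1}
\la x(t)_{>j},x(s)_{>j}\ra=o(1),\qquad\|x(t)_{\leq j}\|\,\|x(s)_{\leq j}\|=C(t,s)+o(1).
\end{align}
If $C(t,s)$ stays bounded away from zero, then
\begin{align}\label{br2}
\frac{x(s)_{\leq j}}{\|x(s)_{\leq j}\|}=\frac{x(t)_{\leq j}}{\|x(t)_{\leq j}\|}+o(1).
\end{align}
Moreover, for any three times,
\begin{align}\label{br3}
C(s,u)\geq C(t,s)C(t,u)-o(1).
\end{align}
\end{lemma}

\begin{proof}
Let $Q_h=\la x(t)_{\leq h},x(s)_{\leq h}\ra$, $\gamma_h=Q_h-Q_{h-1}\geq0$ and $g_h=(q_h(t)q_h(s))^{1/2}\geq Q_h$. By \eqref{zz} and \eqref{st1},
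$$
\frac{C(t,s)^d}{d}=\la\tilde z(x(t)),\tilde z(x(s))\ra+o(1)=\sum_hg_{h-1}^{d-1}\gamma_h+o(1).
$$
Also $\max_h\gamma_h=o(1)$ by \eqref{st1}, so the left-hand side is within $o(1)$ of the Riemann sum $\sum_hQ_{h-1}^{d-1}\gamma_h$. Subtracting, we get
$$
\sum_h(g_{h-1}-Q_{h-1})^{d-1}\gamma_h=o(1).
$$
Fix $\eta>0$. If $C(t,s)>\eta$, the indices with $Q_{h-1}\geq C(t,s)-\eta$ have total weight $\sum\gamma_h\geq\eta-o(1)$. Hence some $j$ satisfies $Q_j\geq C(t,s)-\eta$ and $g_j-Q_j=o(1)$. If $C(t,s)\leq\eta$, the same holds with $j=-1$. Letting $\eta\to0$ slowly gives \eqref{br1}. When $C(t,s)$ is bounded below we have $Q_j/g_j\to1$, which is \eqref{br2}.

In \eqref{br3} we may assume that both factors are bounded below and that $j=j(s,t)\leq j'=j(u,t)$. By \eqref{br2}, $x(u)_{\leq j'}=a\,x(t)_{\leq j'}+o(1)$ with $a=\|x(u)_{\leq j'}\|/\|x(t)_{\leq j'}\|$. By \eqref{br1}, $a$ is bounded and $a\geq C(t,u)-o(1)$. Since all coordinates are nonnegative,
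$$
C(s,u)\geq\la x(s)_{\leq j},x(u)_{\leq j}\ra=a\,C(t,s)+o(1).\qedhere
$$
\end{proof}

\smallskip

\noindent{\bf Compactness of the trajectory.} The next lemma is where the exact exponent in Theorem \ref{thm1} is needed. It says that a set of trees can carry substantial mass at time $t$ only if it has done so for a positive fraction of the past.

\begin{lemma}\label{time}
For every $\eps>0$, there is $c_\eps>0$ such that for all large $t$ and all $A\subset\T$,
$$
m_A(t)\geq\eps\quad\Longrightarrow\quad\int_0^tm_A(u)du\geq c_\eps t.
$$
\end{lemma}

\begin{proof}
By \eqref{st2} and Theorem \ref{thm1}, there is $a=a(\eps)>0$ such that, for large $t$, the mass of $x(t)$ on $A\cap\{n_A\leq at^{2/3}\}$ is less than $\eps/2$. So its mass on $\{n_A>at^{2/3}\}$ is at least $\eps/2$. Lemma \ref{speed} and \eqref{Lam} give
$$
\theta at^{2/3}+\log\frac\eps2\leq K_1t^{1/3}+2\theta^2\int_0^tm_A(u)du
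$$
for a constant $K_1$. It remains to choose $\theta=(K_1+2)a^{-1}t^{-1/3}$.
\end{proof}

\begin{proposition}\label{compact}
For all $\eps,\delta\in(0,1)$, there is $n_0$ such that for all large $t$ the set $\{x(u):\delta t\leq u\leq t\}$ is covered by $n_0$ open balls of radius $\eps$ centered in it. Consequently,
\begin{align}\label{Clow}
c(\delta):=\inf_{t\geq0}\ \min_{\delta t\leq s,u\leq t}C(s,u)>0.
\end{align}
\end{proposition}

\begin{proof}
Fix $n$, and suppose that this set contains points $x^1,\ldots,x^n$ at mutual distances at least $\eps$. Their scalar products are then at most $1-\eps^2/2$. By \eqref{st1}, we can choose heights $h_i$ such that $y^i=x^i_{>h_i}$ has squared norm $\eps^2/4+o(1)$.

Let $i\neq l$, and let $j$ be the height given by Lemma \ref{branch} for $x^i$ and $x^l$. By \eqref{br1}, one of these two vectors has mass at least $\eps^2/2-o(1)$ above $j$. Thus one of $y^i,y^l$ is supported above $j$, and
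$$
\la y^i,y^l\ra\leq\la x^i_{>j},x^l_{>j}\ra=o(1).
$$
The sets $A_i=\{\tau:y^i_\tau>y^l_\tau\mbox{ for all }l\neq i\}$ are disjoint. The mass of $y^i$ outside $A_i$ is at most $\sum_{l\neq i}\la y^i,y^l\ra=o(1)$, so $x^i$ has mass at least $\eps^2/5$ on $A_i$. Lemma \ref{time} gives
$$
t\geq\sum_{i\leq n}\int_0^tm_{A_i}(u)du\geq n\,c_{\eps^2/5}\,\delta t.
$$
This bounds $n$, and a maximal $\eps$-separated set provides the cover.

For \eqref{Clow}, take $\eps=1/2$. Since the trajectory is connected, any two points of the set are joined by a chain of at most $n_0+1$ steps within the set, each of length at most one. Consecutive points have scalar product at least $1/2$, so \eqref{br3} gives $C(s,u)\geq2^{-n_0-1}-o(1)$. For bounded $t$, we use $C(s,u)\geq x_\circ(s)x_\circ(u)>0$.
\end{proof}

\smallskip

\noindent{\bf The support of the response.} Let $\nu_t(du)=R(t,u)du$ on $[0,t]$. By \eqref{rep}, for every $y\in\ell^2(\T)$,
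\begin{align}\label{test}
\la x(t),z(y)\ra=\frac1d\int\la x(u),y\ra^d\,\nu_t(du).
\end{align}
Taking norms in \eqref{rep} gives $\iint C(s,u)^d\nu_t(ds)\nu_t(du)\leq d$. By \eqref{Clow} and the positivity of $C$, the $\nu_t$-measure of $[0,1]$ and of each dyadic interval $[2^n,2^{n+1}]$ is therefore at most $K$. Summing over these intervals with \eqref{Cup}, we get
\begin{align}\label{UI}
\int_0^{\delta t}C(t,u)\,\nu_t(du)\leq K\delta^{2/(3p)}\quad\mbox{for $1/t\leq\delta\leq1$}.
\end{align}
We now show that the past states which carry the response are normalized truncations of the present state.

\begin{lemma}\label{anc}
Fix $\delta\in(0,1)$. For all $u\in[\delta t,t]$ outside a set of $\nu_t$-measure $o(1)$, we have, with $j=j(u,t)$,
\begin{align}\label{anc1}
x(u)=\frac{x(t)_{\leq j}}{\|x(t)_{\leq j}\|}+o(1),\qquad\|x(t)_{\leq j}\|=C(t,u)+o(1).
\end{align}
\end{lemma}

\begin{proof}
Fix a small $\eps>0$, and call $u\in[\delta t,t]$ bad if $\|x(u)_{\leq j(u,t)}\|\leq1-3\eps$. By \eqref{br1}, \eqref{br2} and \eqref{Clow}, it suffices to show that the bad times are contained in a set of measure $o(1)$.

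Consider a ball from Proposition \ref{compact} that contains $y=x(u_0)$ for some bad $u_0$, and put $j=j(u_0,t)$. The vector $z(y)-z(y_{\leq j})$ equals $z(y)_{>j+1}$. By \eqref{test}, \eqref{st1} and \eqref{br1},
$$
\frac1d\int\left(\la x(u),y\ra^d-\la x(u),y_{\leq j}\ra^d\right)\nu_t(du)\leq\la x(t)_{>j},y_{>j}\ra+\sqrt{\lambda(u_0)}=o(1).
$$
The integrand is nonnegative. When $x(u)$ lies in the ball, it is at least $(1-2\eps)^d-(1-3\eps)^d$. So the times spent in this ball have measure $o(1)$, and there are at most $n_0$ balls.
\end{proof}

\smallskip

\noindent{\bf Proof of Theorem \ref{thm3}.} Let $\rho_t$ be the image of $\nu_t$ under $u\mapsto C(t,u)$. By \eqref{UI} and \eqref{Clow}, the measures $\alpha\rho_t(d\alpha)$ are bounded and tight on $(0,1]$ as $t\to\infty$. Let $\rho$ be a subsequential vague limit of $\rho_t$ on $(0,1]$.

Fix $q\in(0,1)$ and choose $h=h(t)$ with $q_h(t)\to q^2$, which is possible by \eqref{st1}. We apply \eqref{test} to $y=x(t)_{\leq h}$. By \eqref{st1}, the left-hand side is
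$$
\sum_{i\leq h+1}q_{i-1}^\kappa w_i+o(1)=\frac2p\,q^p+o(1).
$$
On the right-hand side, $\la x(u),y\ra\leq C(t,u)$ for all $u$, and \eqref{anc1} gives
$$
\la x(u),y\ra=\frac{\min(C(t,u)^2,q^2)}{C(t,u)}+o(1).
$$
Letting $t\to\infty$ and then $\delta\to0$, with the help of \eqref{UI}, we obtain
$$
\int\min(\alpha^{2d},q^{2d})\,\alpha^{-d}\rho(d\alpha)=\frac{2d}{p}\,q^p .
$$
The right derivative of this identity in the variable $q^{2d}$ is $\int_{(q,1]}\alpha^{-d}\rho(d\alpha)=q^{1-d}$. Therefore
\begin{align}\label{rho}
\rho(d\alpha)=\delta_1(d\alpha)+(d-1)\,d\alpha ,
\end{align}
where $\delta_1$ is the unit mass at $1$. This measure has total mass $d$.

It remains to show that no mass escapes to $\alpha=0$. By \eqref{CKR}, the total mass $\chi(t)=\nu_t([0,t])$ satisfies
$$
\dot\chi(t)=1-\mu(t)\chi(t)+\int_0^t\Sigma(t,u)\chi(u)du.
$$
Here $\mu(t)\to2$. By \eqref{rho} and the tightness above,
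$$
\int_0^t\Sigma(t,u)du=\int\alpha^{d-1}\rho_t(d\alpha)\to2-\frac1d .
$$
At a time when $\chi$ equals its running maximum, we thus have $\dot\chi\leq1-(1/d-o(1))\chi$. Hence $\chi$ is bounded. Let $\bar\chi$ be its upper limit. By \eqref{UI}, the integral of $\Sigma(t,\cdot)$ over a fixed interval tends to zero, so
$$
\dot\chi\leq1-2\chi+\left(2-\frac1d\right)\bar\chi+o(1).
$$
It follows that $2\bar\chi\leq1+(2-1/d)\bar\chi$, that is, $\bar\chi\leq d$. Thus $\rho_t\to\rho$ weakly on $[0,1]$, which is \eqref{FD}.

Finally, this convergence and \eqref{Cup} show that $\limsup_{t\to\infty}\nu_t([0,\delta t])\to0$ as $\delta\to0$. If $s,u\in[\delta t,t]$ both satisfy \eqref{anc1}, the difference inside the absolute value in \eqref{tri} is $o(1)$. That difference is always at most one in absolute value, and \eqref{tri} follows.\hfill$\Box$

\smallskip

\noindent{\bf Proof of Theorem \ref{thm2}.} The upper bound is \eqref{Cup}. For the lower bound, let $a=c(1/2)$ be the constant from \eqref{Clow}, and consider the set of $v\leq t$ with $a/4<C(t,v)<a/2$. By Theorem \ref{thm3}, its $\nu_t$-measure tends to $(p-2)a/4$. By \eqref{Clow} and \eqref{Cup}, for large $t$ it lies in $[\delta t,t/2]$, where $\delta>0$ depends only on $p$. Hence there is $t_0\geq1$ such that
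$$
\int_{\delta t}^{t/2}\Sigma(t,v)dv\geq c\quad\mbox{for $t\geq t_0$}.
$$
Fix $s$, and set $f(T)=\min_{\delta s\leq u\leq T}C(u,s)$ and $T_0=\max(s,t_0)+1$. We have $f(T_0)\geq c$, by \eqref{Clow} if $s\geq t_0$ and by the positivity of $C$ otherwise. For $T\geq T_0$ and $u\in[T,2T]$, equation \eqref{mem} and $\mu\leq2$ give
$$
C(u,s)\geq e^{-2}\int_{u-1}^u\int_{\delta t}^{t/2}\Sigma(t,v)C(v,s)\,dv\,dt\geq cf(T).
$$
Thus $f(2T)\geq cf(T)$ for all $T\geq T_0$. Iterating this inequality gives the lower bound.\hfill$\Box$

\end{document}
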